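\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\He}{H_{\rm eff}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Exponential Accuracy of the Time--Dependent Born--Oppenheimer
Approximation for Coulomb Systems}
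\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the time--dependent Born--Oppenheimer approximation is
exponentially accurate for molecules with Coulomb interactions.

Let the nuclear masses be $\eps^{-4}$. On bounded time intervals we propagate
wave packets with errors at most $C\exp(-\Gamma/\eps^2)$. If an electronic band
has a gap $g$ on its classically allowed region, we also construct an effective
nuclear Hamiltonian that describes all states of bounded energy in that band
with errors at most $C(1+|t|/\eps^2)\exp(-cg^2/\eps^2)$. Here $C$ and $c$ do not
depend on $g$. A two--level example shows that only the value of $c$ can be
improved in this exponent.
\end{abstract}

\section{Introduction}

The subject of this paper is the accuracy of the time--dependent
Born--Oppenheimer approximation for point particles that interact by Coulomb
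forces. Hagedorn and Joye \cite{HJ} approximated the evolution of molecular wave
packets with errors of order $\exp(-\Gamma/\eps^2)$, where $\eps^4$ is the ratio
of the electronic to the nuclear mass. They assumed that the electron
Hamiltonian is analytic in the nuclear positions, which excludes Coulomb
potentials. We remove this restriction. We then pass from wave packets to
arbitrary states of bounded energy, and from bounded times to exponentially long
ones, and we find how the exponent depends on the spectral gap.

Put $\hbar=\eps^2$. We study $i\hbar\,\partial_t\psi=H\psi$ in
$L^2(\R^d,\cH_{\rm el})$, where
\[
H=\hbar^2\,\cT+h(X),\qquad \cT=-\tfrac12\Delta_X .
\]
For a molecule with $K$ nuclei of charges $Z_j>0$ we have
$X=(X_1,\dots,X_K)\in\R^{3K}$ and
\begin{equation}\label{coulomb}
h(X)=-\frac12\sum_n\Delta_{x_n}-\sum_{n,j}\frac{Z_j}{|x_n-X_j|}
+\sum_{n<n'}\frac1{|x_n-x_{n'}|}+\sum_{j<j'}\frac{Z_jZ_{j'}}{|X_j-X_{j'}|}
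+{\rm const}.
\end{equation}
Spin and antisymmetry of the electrons may be included in $\cH_{\rm el}$, and
unequal nuclear masses are handled by rescaling the $X_j$. We choose the
constant so that $h(X)$ exceeds the nuclear repulsion by at least $1$.

The singularities in (\ref{coulomb}) move with $X$. A change of the electron
variables due to Hunziker \cite{Hun} holds them fixed, but it puts electronic
derivatives into the nuclear kinetic energy. In the expansions below these
derivatives do not accumulate. Each factor $\cT$ costs two of them and is
followed by an electronic resolvent, which restores two. Analyticity in the
nuclear variables alone is therefore enough for optimal truncation.

\medskip\noindent{\bf Remarks:}

\smallskip\noindent{\bf 1.}\quad
For analytic interactions, Martinez and Sordoni \cite{MS02} reduced the
molecular evolution to a nuclear one with exponentially small errors, following
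the method of Nenciu and Sordoni \cite{NS}. See \cite{ST,PST} for related
results at finite order. For Coulomb interactions, Hagedorn \cite{H88} propagated
wave packets to any finite order in $\eps$. The strongest Coulomb result we know
is that of Martinez and Sordoni \cite{MS09}, which builds on \cite{KMSW}. It
gives a reduced evolution with error $O((1+|t|)\hbar^\infty)$ while the nuclei
remain in a bounded contractible region with a fixed gap. We know of no earlier
exponential error bound for the Coulomb dynamics.

\smallskip\noindent{\bf 2.}\quad
The exponent $g^2/\hbar$ is the one suggested by the Landau--Zener formula, and
the role of the gap is anticipated in the introduction of \cite{HJ}. Transition
amplitudes for gaps of order $\eps$, and for small fixed gaps in one dimension,
are computed in \cite{HJ98,HJ05}. For the dependence on the gap in the simpler
adiabatic problem, see \cite{M94,EH}.

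\smallskip\noindent{\bf 3.}\quad
We borrow several tools. Analytic WKB estimates on nested domains, the
quasi-norms of Section \ref{est}, and contour integrals of a formal resolvent
come from Sj\"ostrand \cite{Sj82,Sj93}. Our series are those of Kato
\cite{Kato} and des Cloizeaux \cite{Clo}, with $\cT$ as the perturbation. Jecko
\cite{Jec} combined Hunziker's transformation with analytic elliptic regularity
to study electron densities. The Wronskian argument for level spacings is in the
spirit of \cite{KS}.

\subsection{Hypotheses}

Let $\Lambda\ge1$ be a self-adjoint operator on the separable space
$\cH_{\rm el}$. Let $\cH^s$ be the associated scale of spaces, with norms
$\|v\|_s=\|\Lambda^sv\|$. We assume that $h(X)\ge1$ is a measurable family of
self-adjoint operators and that $H$ is defined as a form sum. Let
$\Xi\subset\R^d$ be open.

\begin{itemize}
\item[{\bf H$_0$}] For each $X_0\in\Xi$ there are $r_0,M>0$ and a strongly
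continuous family of unitary operators $U(X)$, $|X-X_0|<r_0$, with the following
properties.
\begin{itemize}
\item[(i)] The operator $\tilde h(X)=U(X)h(X)U(X)^{-1}$ has domain $\cH^2$, and
$\|v\|_2\le M\|\tilde h(X)v\|$. It extends holomorphically to the complex ball
$|X-X_0|<r_0$, with norm at most $M$ from $\cH^2$ to $\cH^0$.
\item[(ii)] For $v\in\cH^1$, the vector $U(X)^{-1}v$ is $C^1$ in $\cH^0$, and
$\partial_jU^{-1}v=U^{-1}\cA_jv$. The operators $\cA_j(X)$ extend
holomorphically to the same ball, with norms at most $M$ from $\cH^1$ to $\cH^0$
and from $\cH^2$ to $\cH^1$.
\end{itemize}
\end{itemize}
We call such a family a {\it chart}. We combine {\bf H$_0$} with one of two
spectral hypotheses.
\begin{itemize}
\item[{\bf H$_1$}] On $\Xi$, $h(X)$ has a continuous isolated eigenvalue $E(X)$
of constant finite multiplicity, with spectral projection $P(X)$. The solution
of $\dot a=\eta$, $\dot\eta=-\nabla E(a)$ under consideration has $a(t)\in\Xi$
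for $0\le t\le T$.
\item[{\bf H$_2$}] The constants $r_0$ and $M$ do not depend on $X_0\in\Xi$.
There are continuous functions $e_-\le e_+\le M$ on $\Xi$, with
$e_\pm(X)\in\sigma(h(X))$, and a number $0<g\le1$, such that $h(X)$ has no
spectrum in $(e_--g,e_-)\cup(e_+,e_++g)$. For some $\cE_*$, the set
\[
\Omega=\{X\in\Xi:\ e_-(X)<\cE_*\}
\]
has distance at least $r_0$ from $\R^d\setminus\Xi$. We let $P(X)$ be the
spectral projection for $[e_-(X),e_+(X)]$.
\end{itemize}

\noindent{\bf Remarks:}\quad 1.\quad The analyticity hypothesis of \cite{HJ}
gives {\bf H$_0$} with $U=1$ and $\cA_j=0$.

2.\quad For the operator (\ref{coulomb}), {\bf H$_0$} and the uniformity in
{\bf H$_2$} are automatic; see Lemma \ref{twist}. Only the spectral conditions
remain.

3.\quad {\bf H$_2$} requires a gap only near the region that is classically
allowed for the band itself. This region may be unbounded and need not be
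contractible. The band may be excited, and levels may cross inside it.

\subsection{Summary of the Main Results}

The precise statements are in Section \ref{mr}. Theorem \ref{packet} extends the
main theorem of \cite{HJ} to {\bf H$_0$} and {\bf H$_1$}, and so to Coulomb
systems.

Under {\bf H$_0$} and {\bf H$_2$}, Theorem \ref{band} provides a nuclear
Hamiltonian $\He$ and an isometry $\cW$ from nuclear to molecular states, such
that
\[
\big\|e^{-itH/\eps^2}\cW f-\cW e^{-it\He/\eps^2}f\big\|
\le C\,(1+|t|/\eps^2)\,e^{-cg^2/\eps^2}\,\|f\|
\]
for all $t$ and all $f$ of energy at most $\cE<\cE_*$. The constants do not
depend on the gap.

Theorem \ref{sharp} exhibits systems satisfying these hypotheses in which the
population of the band changes by a fixed amount before time
$e^{c_1g^2/\eps^2}$. Thus the exponent and the time scale are optimal in this
class, up to the value of $c$. We do not find the best $c$, and the example is a
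two--level system rather than a Coulomb molecule.

\section{Charts and Classical Dynamics}\label{charts}

The following lemma is Hunziker's construction in the form we need. We prove it
in Section \ref{tech}.

\begin{lem}\label{twist}
With $\Lambda=(1-\Delta_x)^{1/2}$, the operator (\ref{coulomb}) satisfies
{\bf H$_0$} at every configuration of distinct nuclei. For a given molecule,
$r_0$ and $M$ depend only on a lower bound for the internuclear distances.
\end{lem}

\noindent Since $h(X)$ exceeds the nuclear repulsion, an upper bound on $e_+$
supplies such a lower bound.

In a chart we write $\tilde u=Uu$. If $\tilde u$ is $C^1$ with values in
$\cH^1$, then
\[
U\partial_ju=(\partial_j+\cA_j)\tilde u .
\]
The $\cA_j(X)$ are skew-symmetric for real $X$. By duality, this formula also
holds weakly for $u$ in the form domain of $H$. Thus $\cT$ becomes
$-\frac12\sum_j(\partial_j+\cA_j)^2$, which maps smooth $\cH^2$-valued functions
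to smooth $\cH^0$-valued functions. If $\tilde u$ is smooth, $\cH^2$-valued and
compactly supported, then $u\in D(H)$.

We drop the tildes once a chart is fixed. All of our expansions are built from
$\partial_j$, $h(X)$ and its resolvent. They therefore have a meaning that does
not depend on the chart, and charts are used only to estimate them.

Now assume {\bf H$_1$}. By analytic perturbation theory \cite{Kato}, $E$ is real
analytic. In each chart, $P$ and the reduced resolvent $r=(h-E)^{-1}(1-P)$ are
locally holomorphic as operators from $\cH^0$ to $\cH^2$.

Let the matrices $A(t)$, $B(t)$ solve $\dot A=iB$, $\dot B=iE^{(2)}(a(t))A$,
with $A^tB=B^tA$ and $A^*B+B^*A=2I$ at $t=0$. These relations are preserved.
They imply that $A$ is invertible and that ${\rm Re}\,BA^{-1}=(AA^*)^{-1}>0$
\cite{H98}. Set
\[
S_0(X)=\eta(0)\cdot(X-a(0))+\tfrac i2\,(X-a(0))\cdot B(0)A(0)^{-1}(X-a(0)).
\]
For small $y\in\C^d$, let $X(t,y)$ be the complex trajectory with initial
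position $a(0)+y$ and momentum $\nabla S_0(a(0)+y)$. Since
$\partial_yX(t,0)=A(t)A(0)^{-1}$, the pair $(t,y)$ is a holomorphic coordinate
system near the path. The method of characteristics gives a holomorphic solution
of
\[
\partial_tS+\tfrac12\nabla S\cdot\nabla S+E=0,\qquad S(0,\cdot)=S_0 .
\]
On the path, $S$ and $\nabla S$ are real, and the Hessian of $S$ is $iBA^{-1}$.
Hence
\begin{equation}\label{ImS}
{\rm Im}\,S(t,X)\ge c\,|X-a(t)|^2
\end{equation}
for $0\le t\le T$ and real $X$ near $a(t)$.

\section{The Expansions in Powers of $\hbar$}\label{expand}

\subsection{Wave Packets}

Assume {\bf H$_1$}, and let $\cL=\partial_t+\nabla S\cdot\nabla+\frac12\Delta S$.
Then
\begin{equation}\label{conj}
(H-i\hbar\partial_t)\,e^{iS/\hbar}u
=e^{iS/\hbar}\big[(h-E)u-i\hbar\cL u-\tfrac12\hbar^2\Delta u\big].
\end{equation}
We insert $u=\sum_{n\ge0}\hbar^nu_n$, with $u_n=v_n+u_n^\perp$ and $v_n=Pu_n$.
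Terms with negative index are zero. The bracket vanishes to all orders exactly
when
\begin{equation}\label{rec}
u_n^\perp=r\big(i\cL u_{n-1}+\tfrac12\Delta u_{n-2}\big),\qquad
P\cL v_n=-P\cL u_n^\perp+\tfrac i2P\Delta u_{n-1}.
\end{equation}
Let $p$ be a polynomial. Let $\Phi(X)\in\Ran P(X)$ be a unit vector that is real
analytic in a chart around $a(0)$. We impose
\begin{equation}\label{init}
v_0(0,X)=\eps^{-d/2}\,p\big((X-a(0))/\eps\big)\,\Phi(X),\qquad
v_n(0,X)=0\quad(n\ge1).
\end{equation}
The nuclear factors $\eps^{-d/2}p((X-a(0))/\eps)\,e^{iS_0/\hbar}$ are precisely
the finite combinations of semiclassical wave packets used in \cite{HJ}.

\subsection{The Band}

Assume {\bf H$_2$}. Bold letters denote formal series
$\mathbf Q=\sum_k\lambda^kQ_k$ whose coefficients are differential operators in
$X$. Later we put $\lambda=\hbar^2$. Let $\mathbf H=h+\lambda\cT$ and
$\cR(z)=(h(X)-z)^{-1}$. Locally in $X$, choose a fixed contour $\mathcal C$
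around the band, and define
\begin{equation}\label{kato}
\mathbf R(z)=\sum_{k\ge0}(-\lambda)^k\cR(z)\big(\cT\cR(z)\big)^k,\qquad
\mathbf\Pi=-\frac1{2\pi i}\oint_{\mathcal C}\mathbf R(z)\,dz .
\end{equation}
The series $\mathbf R(z)$ is the formal inverse of $\mathbf H-z$. As for
convergent series, the resolvent identity gives
$\mathbf\Pi^2=\mathbf\Pi=\mathbf\Pi^*$ and $[\mathbf H,\mathbf\Pi]=0$, and
$\Pi_0=P$. Here a star denotes the formal adjoint. Set
\[
\mathbf G=P+\sum_{m\ge1}\binom{-1/2}{m}(P\mathbf\Pi P-P)^m,\qquad
\mathbf W=\mathbf\Pi\mathbf G,\qquad
\mathbf V=\mathbf W^*\mathbf H\mathbf W-P\mathbf HP .
\]

\begin{lem}\label{algebra}
We have $W_0=P$, $V_0=V_1=0$, and
\begin{equation}\label{ident}
\mathbf W^*\mathbf W=P,\qquad
\mathbf H\mathbf W=\mathbf W(P\mathbf HP+\mathbf V),\qquad
\mathbf W^*\mathbf H=(P\mathbf HP+\mathbf V)\mathbf W^* .
\end{equation}
In any chart, $W_k$, $W_k^*$ and $V_k$ have order at most $k$.
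\end{lem}

\begin{proof}
We have $\mathbf W^*\mathbf W=\mathbf G(P\mathbf\Pi P)\mathbf G=P$. Hence
$\mathbf\Pi-\mathbf W\mathbf W^*$ is idempotent. Its constant term is zero, so
it vanishes. The other two identities now follow from
$[\mathbf H,\mathbf\Pi]=0$. The relation $\Pi_1=P\Pi_1+\Pi_1P$ gives
$P\Pi_1P=0$. Thus $W_1=\Pi_1P$ and $PW_1=0$, which gives $V_1=0$.

Conjugation by $e^{i\zeta\cdot X}$ replaces $\cT$ by
$\cT-i\zeta\cdot(\nabla+\cA)+\frac12\zeta\cdot\zeta$. Let $\mathbf R_\zeta$ be
the formal resolvent obtained by omitting the last, scalar, term. Then
\[
e^{-i\zeta\cdot X}\,\mathbf R(z)\,e^{i\zeta\cdot X}
=\sum_{m\ge0}\frac{(-\lambda\,\zeta\cdot\zeta/2)^m}{m!}\,
\partial_z^m\mathbf R_\zeta(z).
\]
The terms with $m\ge1$ integrate to zero around $\mathcal C$. The coefficient of
$\lambda^k$ in $\mathbf R_\zeta$ has degree at most $k$ in $\zeta$. So $\Pi_k$
has order at most $k$.

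This property is stable under products, and passes to $\mathbf W$, $\mathbf W^*$
and $\mathbf W^*h\mathbf W$. Finally, let $\cT_0=-\frac12\sum_j\partial_j^2$ in
the chart. The operator $\cT W_k-W_k\cT_0$ has order at most $k+1$, and
$\mathbf W^*\mathbf W\cT_0=P\cT_0$. So for $k\ge2$ the coefficient of
$\lambda^k$ in $\lambda\mathbf W^*\cT\mathbf W$ has order at most $k$.
\end{proof}

\section{The Main Results}\label{mr}

Let $F\in C_c^\infty(\R^d)$ equal $1$ near the origin and have sufficiently
small support. With the solution of (\ref{rec}) and (\ref{init}), define
\[
\Psi_*(X,t)=F(X-a(t))\,e^{iS(t,X)/\hbar}\sum_{n=0}^N\hbar^nu_n(t,X).
\]

\begin{thm}\label{packet}
Assume {\bf H$_0$} and {\bf H$_1$}. Let $N=\lfloor\gamma/\eps^2\rfloor$ with
$\gamma>0$ sufficiently small. There are $C,\Gamma>0$ such that, for small
$\eps$ and $0\le t\le T$,
\[
\big\|e^{-itH/\eps^2}\Psi_*(0)-\Psi_*(t)\big\|\le Ce^{-\Gamma/\eps^2},\qquad
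\|(1-P)\Psi_*(t)\|\le C\eps^2 .
\]
For each $b>0$ there are $C_b,\Gamma_b>0$ such that the norm of $\Psi_*(t)$ on
$\{|X-a(t)|>b\}$ is at most $C_be^{-\Gamma_b/\eps^2}$.
\end{thm}

Under {\bf H$_2$}, the nuclear Hilbert space is
\[
\cN=\{f\in L^2(\Omega,\cH_{\rm el}):\ f(X)\in\Ran P(X)\}.
\]
For a simple level it is the space of sections of a line bundle over $\Omega$.
Let $\iota$ be its inclusion in $L^2(\R^d,\cH_{\rm el})$, and put
$P_\Omega=\iota\iota^*$. The restriction of the form of $H$ to $\cN$ is closed
and densely defined. It defines the usual adiabatic Hamiltonian $H_{\rm ad}$,
which acts as $PHP$.

\begin{thm}\label{band}
Assume {\bf H$_0$} and {\bf H$_2$}, and let $1\le\cE<\cE_*$. There are $C,c>0$,
depending only on $d$, $r_0$, $M$, $\cE$ and $\cE_*$, for which the following
holds whenever $\hbar\le cg^2$. There exist an isometry
$\cW:\cN\to L^2(\R^d,\cH_{\rm el})$ and a self-adjoint operator $\He$ on $\cN$
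with
\[
\|\cW-\iota\|\le C\hbar/g^2,\qquad \|\He-H_{\rm ad}\|\le C\hbar^2/g^4 .
\]
With $\Pi=\cW\cW^*$, each of the operators
\begin{align}
&\big(e^{-itH/\hbar}\,\cW-\cW\,e^{-it\He/\hbar}\big)\,\one(\He\le\cE),
\label{A}\\
&\big(\cW^*e^{-itH/\hbar}-e^{-it\He/\hbar}\,\cW^*\big)\,\one(H\le\cE),
\label{B}\\
&\big[\,e^{-itH/\hbar},\,\Pi\,\big]\,\one(H\le\cE)\label{Cc}
\end{align}
has norm at most $C(1+|t|/\hbar)\,e^{-cg^2/\hbar}$ for all $t\in\R$.
\end{thm}

The operators $\cW$ and $\He$ are explicit. They come from truncating
$\mathbf W$ and $\mathbf V$ at an order proportional to $g^2/\hbar$ and cutting
off large momenta; see (\ref{defs}). By (\ref{Cc}), every unit vector
$\psi\in\Ran\one(H\le\cE)$ satisfies
\begin{equation}\label{pop}
\Big|\,\|P_\Omega e^{-itH/\hbar}\psi\|^2-\|P_\Omega\psi\|^2\,\Big|
\le C\hbar/g^2+C(1+|t|/\hbar)\,e^{-cg^2/\hbar}.
\end{equation}

To test this bound, take $d=1$, $\cH_{\rm el}=\C^2$, and
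\begin{equation}\label{model}
h(X)=4+\tfrac12X^2+bX\sigma_3+\tfrac12g\,\sigma_1,\qquad1\le b\le2,
\end{equation}
where the $\sigma_j$ are Pauli matrices. The upper eigenvalue satisfies
{\bf H$_0$} and {\bf H$_2$} with gap $g$, $\Xi=(-5,5)$ and $\cE_*=9$. The
constants $r_0$ and $M$ do not depend on $b$ or $g$. We take $\cE=8$.

\begin{thm}\label{sharp}
There are $\mu,c_1,g_0>0$ with the following property. For each $0<g\le g_0$ and
all sufficiently small $\hbar$, there exist $b\in[1,2]$, a unit vector
$\psi\in\Ran\one(H\le8)$, and a time $0\le t\le e^{c_1g^2/\hbar}$, for which the
left side of (\ref{pop}) is at least $\mu$.
\end{thm}

\noindent In particular, the bound on (\ref{Cc}) fails for $c>c_1$, for any
choice of projections $\Pi$ with $\|\Pi-P_\Omega\|\to0$ as $\hbar\to0$.

\section{Analyticity Properties}\label{AP}

In this section we assume {\bf H$_2$}. Whenever {\bf H$_2$} is in force,
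constants $C$ and $c$ depend only on the data listed in Theorem \ref{band}.

By {\bf H$_0$}(i) and a Neumann series, each point of $\sigma(h(X))\cap[0,M]$
lies within $C|X-X'|$ of $\sigma(h(X'))$ when $X'$ is close to $X$. Together with
continuity and the gap, this shows that $e_\pm$ are locally Lipschitz with
constant $C$.

Put $\delta=(\cE_*-\cE)/5$ and $\cE_j=\cE+j\delta$. Choose $R\le r_0/4$ so that
$e_-$ varies by less than $\delta$ on every ball of radius $3R$ in $\Xi$. Tile
$\R^d$ by cubes $\mathcal Q_i$ of diameter $R/2$. From now on $X_i$ denotes the
center of $\mathcal Q_i$. Let $I$ be the set of $i$ with
${\rm dist}(X_i,\Omega)\le R/2$, and fix a chart $U_i$ centered at $X_i$ for
each $i\in I$. Write $B_s$ for the ball of radius $s$ about the origin. To a
function $u$ we associate
\[
\vec u(y)=\big(U_i(X_i+y)\,u(X_i+y)\big)_{i\in I},\qquad y\in B_{3R}.
\]
The direct sum of the charts obeys the same bounds as a single chart, and the
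balls have bounded overlap. So we can estimate $\vec u$ as though there were
only one chart.

We use Ehrenpreis cut-offs \cite[Section 1.4]{Hor}. Convolving
$\lfloor1/\hbar\rfloor$ bump functions of width proportional to $\hbar$ gives
$0\le\varphi\in C_c^\infty(B_{R/4})$ with $\int\varphi=1$ and
$\|(\hbar\partial)^\alpha\varphi\|_{L^1}\le C^{|\alpha|}$ for
$|\alpha|\le1/\hbar$. Set
\[
\chi_i=\one_{\mathcal Q_i}*\varphi,\qquad\chi=\one_{B_{3R/2}}*\varphi,\qquad
\theta=\sum_{i\in I\setminus I_1}\chi_i,\qquad
I_1=\{i\in I:\ e_-(X_i)>\cE_4\}.
\]
The derivatives $(\hbar\partial)^\alpha$ of these functions are bounded by
$C^{|\alpha|}$ for $|\alpha|\le1/\hbar$. We have $\sum_{i\in I}\chi_i=1$ on
$\Omega$ and $\supp\theta\subset\Omega$. For $i\in I_1$ we have $e_->\cE_3$ on
$X_i+B_{3R}$.

Next fix a real point $X'\in X_i+B_{2R}$. Let $\mathcal C$ be the rectangle with
sides ${\rm Re}\,z=e_\pm(X')\pm g/2$ and ${\rm Im}\,z=\pm1$. At $X'$, the norm of
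$\cR(z)$ from $\cH^0$ to $\cH^2$ is at most $C/(g+|{\rm Im}\,z|)$ on
$\mathcal C$. By a Neumann series, this persists on the complex polydisc of
radius $\rho=c_0g$ about $X'$, if $c_0$ is small. At the real points of the
polydisc, $\mathcal C$ encloses exactly the band. On the polydisc we obtain
\begin{equation}\label{res}
\|P\|_{0\to2}\le C,\qquad
\oint_{\mathcal C}\|\cR(z)\|_{0\to2}^{k+1}\,|dz|\le C^{k+1}g^{-k}\quad(k\ge1).
\end{equation}
The first bound follows from the second one with $k=1$, because the resolvent
identity gives $\|P(X)-P(X')\|_{0\to2}\le C\rho/g$.

Finally, states of bounded energy satisfy analytic estimates in the charts. Let
$\cK=\Ran\one(H\le\cE_2)$. The next lemma is proved in Section \ref{tech}.

\begin{lem}\label{regular}
For $\hbar\le c$, $\psi\in\cK$ and $|\alpha|\le1/\hbar-2$,
\[
\|(\hbar\partial)^\alpha\vec\psi\,\|_{L^2(B_{2R},\,\cH^2)}
\le C^{|\alpha|+1}\|\psi\| .
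\]
\end{lem}

\section{Estimates of the Coefficients}\label{est}

\subsection{The Amplitudes $u_n$}

By linearity, and up to a factor $\eps^{-d/2-|\alpha|}$, it suffices to treat
$v_0(0,X)=(X-a(0))^\alpha\Phi(X)$.

\begin{prop}\label{wkb}
Assume {\bf H$_0$} and {\bf H$_1$}. With these data, (\ref{rec}) has a solution
on a neighborhood of $\{(t,a(t)):0\le t\le T\}$ that does not depend on $n$. In
finitely many charts, the $u_n$ extend holomorphically to fixed complex
neighborhoods, where $\|u_n\|_2\le C^{n+1}n!$. At $X=a(t)$, $u_n$ vanishes to
order at least $|\alpha|-2n$, and $u_n^\perp$ to order at least $|\alpha|-2n+2$.
\end{prop}

\begin{proof}
By compactness there is $\tau>0$ such that, for every $t_0\in[0,T]$, the points
$a(t)$ with complex $|t-t_0|\le2\tau$ lie in one chart in which $P$ and $r$ are
holomorphic. Suppose that the $v_n(t_0,\cdot)$ are holomorphic in that chart and
bounded by $C^{n+1}n!$ on a fixed neighborhood of $a(t_0)$. For small $\varrho$,
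we work in the coordinates $(t,y)$ on the set where
\[
D=1-\frac{|t-t_0|}{2\tau}-\frac{|y|}\varrho>0,
\qquad\mbox{with the norms}\qquad[u]_n=\sup D^n\|u\|_2 .
\]
There $\cL=\partial_t+\frac12\Delta S+\nabla S\cdot\cA$. Cauchy's formula on
discs of radius proportional to $D/(n+2)$ gives
$[\partial u]_{n+1}\le C(n+1)[u]_n$ for any first derivative. Integration along
the segment from $t_0$ to $t$ gives
$[\int_{t_0}^tu]_n\le(2\tau/n)[u]_{n+1}$ for $n\ge1$.

Since $r$ and $P$ map $\cH^0$ to $\cH^2$, the first equation in (\ref{rec})
yields
\[
[u_n^\perp]_n\le C\big(n[u_{n-1}]_{n-1}+n^2[u_{n-2}]_{n-2}\big).
\]
The right side $\phi_n$ of the second equation satisfies
$[\phi_n]_{n+1}\le C(n[u_n^\perp]_n+n^2[u_{n-1}]_{n-1})$. That equation is the
ordinary differential equation
\[
\partial_tv_n=\big(\partial_tP-P(\tfrac12\Delta S+\nabla S\cdot\cA)P\big)v_n
+\phi_n .
\]
Its coefficient is bounded on $\cH^2$, and its solutions stay in $\Ran P$. Thus
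$u_0$ is bounded, and
\[
[u_n]_n\le C\big(\sup\|v_n(t_0,\cdot)\|_2+n[u_{n-1}]_{n-1}
+n^2[u_{n-2}]_{n-2}\big).
\]
Induction gives $[u_n]_n\le C_1^{n+1}n!$. The operator $\cL$ does not lower the
order of vanishing at $y=0$, and $\Delta$ lowers it by at most two. So the stated
orders also follow by induction.

To continue from $t_1=t_0+\tau$ we must change charts. Transport an orthonormal
basis of $\Ran P(a(t_1))$ along the rays $X=a(t_1)+sw$ by the rule
$P\,\partial_s\Phi_l=0$. This frame does not depend on a chart. In any chart it
solves $\partial_s\Phi_l=(\partial_sP-P(w\cdot\cA)P)\Phi_l$, so it is
holomorphic. The scalars $\la\Phi_l,v_n(t_1)\ra$ extend holomorphically, with
bounds $C^{n+1}n!$, as we see in the old chart. Hence
$v_n(t_1)=\sum_l\la\Phi_l,v_n(t_1)\ra\Phi_l$ is admissible data in the new one.

The old and new solutions agree near $(t_1,a(t_1))$, by induction on $n$. Indeed,
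$u_n^\perp$ is given by the same formula for both, and the scalars
$\la\Phi_l,v_n\ra$ solve the same analytic Cauchy problem. Finitely many steps
cover $[0,T]$.
\end{proof}

\subsection{The Operators $W_k$ and $V_k$}

Set $\kappa=\hbar/g^2$ and $0^0=1$.

\begin{prop}\label{coeff}
Assume {\bf H$_0$} and {\bf H$_2$}, and let $\mathbf Q$ be $\mathbf W$,
$\mathbf W^*$ or $\mathbf V$. In the chart $U_i$, on $X_i+B_{2R}$,
\[
\hbar^{2k}Q_k=\sum_{|\alpha|\le k}b_{k,\alpha}(X)(\hbar\partial)^\alpha,\qquad
\|(\hbar\partial)^\beta b_{k,\alpha}\|_{0\to2}\le C^{|\beta|+1}(C\kappa k)^k,
\]
whenever $k\le g/\hbar$ and $|\beta|\le g/\hbar$.
\end{prop}

\begin{proof}
Fix $X'$ as in Section \ref{AP}, and let $\mathcal P_s$ be the polydisc of
radius $s\rho$ about $X'$. Let $\nu_k(\mathbf Q)$ be the best constant in
\[
\sup_{\mathcal P_{s'}}\|Q_ku\|_2\le\nu_k(\mathbf Q)
\left(\frac{k^2}{g\rho^2(s-s')^2}\right)^{k}\sup_{\mathcal P_s}\|u\|_0,
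\]
for holomorphic $u$ and $0<s'<s\le1$. For a product $Q_jQ'_l$, divide $s-s'$ in
the ratio $j:l$. This shows that
$\nu_k(\mathbf Q\mathbf Q')\le\sum_{j+l=k}\nu_j(\mathbf Q)\nu_l(\mathbf Q')$.
So $\sum_k\nu_k\,x^k$ is a submultiplicative norm for each $x>0$.

Cauchy's formula gives
\begin{equation}\label{Tcauchy}
\sup_{\mathcal P_{s'}}\|\cT u\|_0\le C\rho^{-2}(s-s')^{-2}
\sup_{\mathcal P_s}\|u\|_2 .
\end{equation}
We use this $k$ times in (\ref{kato}), with steps $(s-s')/k$, and apply
(\ref{res}). The result is $\nu_k(\mathbf\Pi)\le C^{k+1}$. The series
$P\mathbf\Pi P-P$ has no constant term, so its norm is at most $1/2$ for a fixed
small $x$. Hence $\mathbf G$, $\mathbf W$ and $\mathbf W^*=\mathbf G\mathbf\Pi$
satisfy $\nu_k\le C^{k+1}$. So does $\mathbf V$, since $h$ maps $\cH^2$ to
$\cH^0$ and, by (\ref{Tcauchy}), $\lambda\cT$ counts as a term with $k=1$.

By Lemma \ref{algebra}, $Q_k=\sum_{|\alpha|\le k}q_{k,\alpha}\partial^\alpha$.
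Apply $Q_k$ to $(X-X'')^\alpha v/\alpha!$ and evaluate at
$X''\in\mathcal P_{1/2}$. Since $k^{|\alpha|}/\alpha!\le e^{dk}$, we get
\[
\|q_{k,\alpha}(X'')\|_{0\to2}
\le C^{k+1}\Big(\frac{k^2}{g\rho^2}\Big)^k\frac{(2\rho)^{|\alpha|}}{\alpha!}
\le C_1^{k+1}\,g^{-k}\,(k/g)^{2k-|\alpha|}.
\]
Now $b_{k,\alpha}=\hbar^{2k-|\alpha|}q_{k,\alpha}$, with $2k-|\alpha|\ge k$ and
$\hbar k/g\le1$. This proves the bound for $\beta=0$ on $\mathcal P_{1/2}$. By
Cauchy's formula, applying $(\hbar\partial)^\beta$ at $X'$ costs a factor
$(C\hbar|\beta|/g)^{|\beta|}\le C^{|\beta|}$.
\end{proof}

\section{Exponential Error Bounds}\label{err}

\subsection{Proof of Theorem \ref{packet}}

We use the normalization of Proposition \ref{wkb}. For
$u=\sum_{n\le N}\hbar^nu_n$, the bracket in (\ref{conj}) equals
\[
-\hbar^{N+1}\big(i\cL u_N+\tfrac12\Delta u_{N-1}\big)
-\tfrac12\hbar^{N+2}\Delta u_N .
\]
Its norm is at most $C(C\hbar N)^N\le Ce^{-N}$ if $\gamma$ is small. For such
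$\gamma$, the function $u$ and its first derivatives in the charts are bounded.
Terms in which $F$ is differentiated are then exponentially small by
(\ref{ImS}). Duhamel's formula gives the first estimate, since powers of $\eps$
are absorbed by decreasing $\Gamma$. The localization also follows from
(\ref{ImS}).

The function $\eps^{-d/2}|X-a(t)|^ke^{iS/\hbar}$ has norm $O(\eps^k)$ on the
support of $\Psi_*$. So the orders of vanishing show that each term
$\eps^{-d/2-|\alpha|}\hbar^nu_n^\perp$ contributes $O(\eps^2)$ to $(1-P)\Psi_*$.
The terms with $n>|\alpha|$ together contribute
$O(\eps^{-|\alpha|}\hbar^{|\alpha|+1})=O(\eps^2)$. \qed

\subsection{Optimal Truncation for the Band}

We turn to Theorem \ref{band}. Let $\kappa\le\gamma$ and
$N=\lfloor\gamma/\kappa\rfloor$. The constants below do not depend on $\gamma$.
We impose finitely many smallness conditions on $\gamma$, and at the end we take
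$c=\gamma/2$. We write $x\simeq y$ for vectors or operators with
$\|x-y\|\le Ce^{-N/2}$. Set
\[
W_{(N)}=\sum_{k=0}^N\hbar^{2k}W_k,\qquad
V_{(N)}=\sum_{k=2}^N\hbar^{2k}V_k,\qquad H_{(N)}=PHP+V_{(N)} .
\]

We call $u$ {\it regular} if
$\|(\hbar\partial)^\alpha\vec u\|_{L^2(B_{2R},\cH^2)}\le C^{|\alpha|+1}$ for
$|\alpha|\le n$. By Lemma \ref{regular}, unit vectors in $\cK$ are regular with
$n=20N$, and $20N\le g/\hbar$. Each operation below uses at most $3N$
derivatives, and at most six are applied in succession. We therefore suppress
$n$.

By Leibniz' rule, multiplication by our cut-offs preserves regularity. The
operators $h$ and $\hbar^2\cT$ preserve the bounds with $\cH^0$ in place of
$\cH^2$. If $u$ obeys these weaker bounds, Proposition \ref{coeff} shows that
$\hbar^{2k}Q_ku$ is $(C\kappa k)^k$ times a regular function. For small $\gamma$,
\begin{equation}\label{sums}
\sum_{k=1}^N(C\kappa k)^k\le C'\kappa,\qquad
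\sum_{k=2}^N(C\kappa k)^k\le C'\kappa^2,\qquad
\sum_{k+l\ge N}(C\gamma)^{k+l}\le e^{-N}.
\end{equation}
So $W_{(N)}$, $W_{(N)}^*$ and $H_{(N)}$ preserve regularity.

When we truncate (\ref{ident}), all terms of degree at most $N$ in $\lambda$
cancel. Each remaining term is a product $\hbar^{2k+2l}Q_kQ'_l$ with $k,l\le N$
and $k+l>N$, or a product of $\hbar^{2N}Q_N$ with $\hbar^2\cT$ or
$\hbar^2P\cT P$. Since $\kappa N\le\gamma$, the last sum in (\ref{sums}) controls
them. Thus, for regular $u$, the functions
\begin{equation}\label{trunc}
(W_{(N)}^*W_{(N)}-P)u,\qquad(HW_{(N)}-W_{(N)}H_{(N)})u,\qquad
(W_{(N)}^*H-H_{(N)}W_{(N)}^*)u
\end{equation}
have norm at most $Ce^{-N}$ on the union of the balls $X_i+B_{2R}$.

We also need a momentum cut-off. Suppose that
$\|(\hbar\partial)^\alpha G\|_{L^2(\R^d)}\le C_0^{|\alpha|+1}$ for
$|\alpha|\le n+N$. Let $\mathsf F$ be the Fourier multiplier
$\one(\max_j|\hbar\partial_j|\le L)$, with $L\ge eC_0$. Plancherel's theorem
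gives, for $|\alpha|\le n$,
\begin{equation}\label{split}
\|(\hbar\partial)^\alpha(1-\mathsf F)G\|\le d\,C_0^{|\alpha|+1}e^{-N},\qquad
\|(\hbar\partial)^\alpha\mathsf FG\|\le L^{|\alpha|}\|G\| .
\end{equation}

\subsection{The Classically Forbidden Region}

A state in $\cK$ need not be small where $e_->\cE_3$, because other bands may be
allowed there. We show that its component in our band is small there.

\begin{lem}\label{agmon}
Let $\psi\in\cK$ be a unit vector and $f=W_{(N)}^*\psi$. Restricted to the
indices in $I_1$,
\[
\|(\hbar\partial)^\alpha\vec f\,\|_{L^2(B_{R/2},\,\cH^2)}
\le C^{|\alpha|+1}e^{-N/2},\qquad|\alpha|\le3N .
\]
\end{lem}

\begin{proof}
We write $f$ for $(\vec f_i)_{i\in I_1}$. Put $\omega(y)=e^{-N|y|^2/R^2}$,
$w=\chi\omega$ and $G=wf$. Cauchy's formula on polydiscs of radius
$\hbar|\beta|$ gives
$|(\hbar\partial)^\beta\omega^{\pm1}|\le C^{|\beta|}\omega^{\pm1}$ on $B_{2R}$
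for $\hbar|\beta|\le1$. So $G$ is regular and compactly supported. By
(\ref{split}),
$\|(\hbar\partial)^\alpha G\|\le C^{|\alpha|+1}(\|G\|+e^{-N})$. On $B_R$ we have
$f=\omega^{-1}G$, and outside $B_R$ we have $\omega\le e^{-N}$. Therefore
\begin{equation}\label{weighted}
\|\omega\,(\hbar\partial)^\alpha f\|_{L^2(B_{2R})}
\le C^{|\alpha|+1}(\|G\|+e^{-N}).
\end{equation}
Proposition \ref{coeff} now gives
$\|wV_{(N)}f\|\le C\kappa^2(\|G\|+e^{-N})$.

Let $q$ be the quadratic form of $H$ in the chart. Since $Pf=f$, $e_->\cE_3$,
and $\hbar|\nabla w|\le C\gamma w+Ce^{-N}$,
\[
{\rm Re}\,\la w^2f,PHPf\ra=q(G)-\tfrac12\hbar^2\big\||\nabla w|f\big\|^2
\ge\cE_3\|G\|^2-C(\gamma\|G\|+e^{-N})^2 .
\]
Let $m$ be the supremum of $\|G\|$ over unit vectors $\psi\in\cK$. It is finite.
By (\ref{trunc}), $H_{(N)}f$ equals $W_{(N)}^*H\psi$ up to $Ce^{-N}$. Also
$H\psi\in\cK$ and $\|H\psi\|\le\cE_2$. So
$\|wH_{(N)}f\|\le\cE_2m+Ce^{-N}$. We combine these estimates and take the
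supremum over $\psi$ to get
\[
(\cE_3-\cE_2)\,m^2\le C\gamma^2m^2+Ce^{-N}m+Ce^{-2N}.
\]
For small $\gamma$ this gives $m\le Ce^{-N}$. Since $\omega\ge e^{-N/4}$ on
$B_{R/2}$, the claim follows from (\ref{weighted}) and $f=Pf$.
\end{proof}

Define $J=\theta W_{(N)}^*$ and $J'=W_{(N)}J$ on $\cK$, and extend both by zero
on $\cK^\perp$. For a unit vector $\psi\in\cK$, the functions $J\psi$ and
$J'\psi$ are regular and supported in $\supp\theta$. They lie in $D(H)$, and
$J\psi\in\cN$. Hence $J\psi\in D(H_{\rm ad})$ and
$H_{\rm ad}J\psi=PHPJ\psi$.

On $\Omega$ we have $f-\theta f=\sum_{i\in I_1}\chi_if$. We estimate each
$\chi_if$ and $H_{(N)}\chi_if$ in its own chart by Lemma \ref{agmon}. Together
with (\ref{trunc}), this gives
\begin{equation}\label{J}
\one_\Omega W_{(N)}^*\psi\simeq J\psi,\qquad H_{(N)}J\psi\simeq JH\psi .
\end{equation}

\subsection{Proof of Theorem \ref{band}}

For $\mathbf Q=\mathbf W^*$ or $\mathbf V$, let
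$Q_+=\sum_{k=1}^N\hbar^{2k}Q_k$. Define the bounded operator
\[
\widehat{\mathbf Q}=\sum_{i\in I}U_i^{-1}\,\chi_i\,Q_+\,\mathsf F\,
\chi(\cdot-X_i)\,U_i ,
\]
where $Q_+$ is written in the chart $U_i$. We fix $L$ so large that
(\ref{split}) applies to all the regular functions that occur below. Their
constants depend on neither $L$ nor $\gamma$, so we may choose $\gamma$
afterwards. By Proposition \ref{coeff} and (\ref{sums}),
$\|\widehat{\mathbf W^*}\|\le C\kappa$ and
$\|\widehat{\mathbf V}\|\le C\kappa^2$.

By (\ref{split}), we may drop $\mathsf F$ when these operators or their adjoints
act on a regular function $u$. Since $\chi(\cdot-X_i)=1$ near $\supp\chi_i$,
\begin{equation}\label{real}
\one_\Omega\widehat{\mathbf Q}u\simeq\one_\Omega Q_+u,\qquad\mbox{and}\qquad
(\widehat{\mathbf Q})^*u\simeq Q_+^*u\quad\mbox{if }\supp u\subset\Omega .
\end{equation}
We now define
\begin{equation}\label{defs}
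\begin{gathered}
\cW_0=\big(1+(\widehat{\mathbf W^*})^*\big)\iota,\qquad
\cW=\cW_0(\cW_0^*\cW_0)^{-1/2},\\
\He=H_{\rm ad}+\tfrac12\,\iota^*
\big(\widehat{\mathbf V}+(\widehat{\mathbf V})^*\big)\iota .
\end{gathered}
\end{equation}
Then $\cW$ is an isometry, $\He\ge0$ is self-adjoint, and the first two
estimates of the theorem hold.

Let $\Theta_j=\one(H\le\cE_j)$ and $\cF_j=\one(\He\le\cE_j)$. Equations
(\ref{trunc}), (\ref{J}) and (\ref{real}) give $\cW_0^*\Theta_2\simeq J$,
$\cW_0J\simeq J'$ and $\cW_0^*\cW_0J\simeq J$. The last relation implies
$(\cW_0^*\cW_0)^{-1/2}J\simeq J$, because $|s^{-1/2}-1|\le C|s-1|$ on the
spectrum. Therefore
\begin{equation}\label{four}
\cW^*\Theta_2\simeq J,\qquad\Pi\Theta_2\simeq J',\qquad\He J\simeq JH,\qquad
HJ'\simeq J'H .
\end{equation}
The third relation follows from (\ref{J}) and (\ref{real}). For the fourth, we
use
\[
HJ'\simeq W_{(N)}H_{(N)}J\simeq\cW_0H_{(N)}J\simeq\cW_0JH\simeq J'H .
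\]
Duhamel's formula applied to the last two relations in (\ref{four}) proves the
bounds on (\ref{B}) and (\ref{Cc}). It does so with $\Theta_2$ in place of
$\one(H\le\cE)$.

For (\ref{A}) we claim that
\begin{equation}\label{claim}
(1-\Theta_2)\,\cW\cF_0\simeq0 .
\end{equation}
Let $H_1,H_2\ge0$ be self-adjoint and let $Z$ be bounded. If $a_1>a_2$ and
$Y=\one(H_1>a_1)\,Z\,\one(H_2\le a_2)$, then
\[
a_1\|Y\|\le\|H_1Y\|\le a_2\|Y\|+\|(H_1Z-ZH_2)\one(H_2\le a_2)\| .
\]
We apply this to $Z=J'$, $J^*$ and $JJ^*$, using (\ref{four}), and obtain
\[
(1-\Theta_2)J'\Theta_1\simeq0,\qquad(1-\Theta_1)J^*\cF_0\simeq0,\qquad
(1-\cF_1)JJ^*\cF_0\simeq0 .
\]
Take a unit vector $f\in\Ran\cF_0$, and put $\phi=(1-\Theta_2)\cW f$. Then
$\cW f=\Pi\Theta_2\cW f+\Pi\phi$ and $\Theta_2\cW f\simeq\Theta_1J^*f$. So
$\phi\simeq(1-\Theta_2)\cW\,\cW^*\phi$. Also $\cW^*\phi\simeq f-JJ^*f$, so
$\cW^*\phi\simeq\cF_1\cW^*\phi$. Hence
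\[
\|\phi\|\le\|(1-\Theta_2)\cW\cF_1\|\,\|\phi\|+Ce^{-N/2}.
\]
The forms of $H$ and $H_{\rm ad}$ agree on $\cN$. Thus, for $f_1\in\Ran\cF_1$,
we have $\cE_2\|(1-\Theta_2)f_1\|^2\le(\cE_1+C\kappa^2)\|f_1\|^2$. It follows
that $\|(1-\Theta_2)\cW\cF_1\|\le(\cE_1/\cE_2)^{1/2}+C\kappa$. For small $\gamma$
this is bounded away from $1$, which proves (\ref{claim}).

Now $\psi=\Theta_2\cW f$ satisfies $\Pi\psi\simeq\cW f$ and $\cW^*\psi\simeq f$.
By the bounds on (\ref{Cc}) and (\ref{B}), the vectors
\[
e^{-itH/\hbar}\cW f,\qquad\cW\cW^*e^{-itH/\hbar}\psi,\qquad
\cW e^{-it\He/\hbar}f
\]
agree up to $C(1+|t|/\hbar)e^{-N/2}$. Since
$e^{-N/2}\le2e^{-\gamma g^2/(2\hbar)}$, the theorem follows. \qed

\section{Optimality}\label{opt}

We prove Theorem \ref{sharp}. Here $O(\hbar)$ and $o(1)$ refer to $\hbar\to0$
with $g$ fixed, uniformly in $b$. Constants $C$ and $c$ are absolute, and
$\lambda$ denotes a real number. The projection $P(X)$ on the upper level of
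(\ref{model}) is defined for all real $X$.

The reflection $X\mapsto-X$ combined with $\sigma_1$ commutes with $H$, $P$ and
$P_\Omega$. We restrict to the subspace where it equals $1$. Let
$H_{\rm osc}=\hbar^2\cT+X^2/2$. The subspace has a basis consisting of the $n$th
eigenfunction of $H_{\rm osc}$ times the eigenvector of $\sigma_1$ with
eigenvalue $(-1)^n$. In this basis $H-4$ is a Jacobi matrix, with diagonal and
off-diagonal entries
\[
s_n+(-1)^ng/2,\qquad a_n=b\sqrt{\hbar(n+1)/2},\qquad
\mbox{where }s_n=\hbar(n+\tfrac12).
\]
Its eigenvalues $\lambda_n(b)$ are simple, and hence analytic in $b$. We denote
the normalized eigenvectors by $\psi_n$. The following lemma is proved in
Section \ref{tech}.

\begin{lem}\label{spacing}
There is $c_2>0$ such that, for small $g$ and then small $\hbar$, every
$\lambda_n\in[1,3]$ has distance at least $\Delta=e^{-c_2g^2/\hbar}$ from the
other eigenvalues.
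\end{lem}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\Theta=\one(H\le8)$. Choose a smooth $\xi$ that equals $1$ off $\Omega$ and
$0$ where $e_-\le8.5$, and let $Z=\xi P\Theta$. Since
$[H,\xi P]\Theta=O(\hbar)$, we have $8.5\|Z\|\le8\|Z\|+O(\hbar)$. Thus
$(P-P_\Omega)\Theta=O(\hbar)$.

Put $c_1=2c_2$ and $t_0=\Delta^{-2}$. Suppose that the conclusion fails for a
small $\hbar$. Let $\bar P$ be the average of $e^{itH/\hbar}Pe^{-itH/\hbar}$
over $[0,t_0]$. Then $\|\Theta(\bar P-P)\Theta\|\le2\mu$ for all $b\in[1,2]$.
For $\lambda_n\in[1,3]$, put $p_n=\|P\psi_n\|^2$. Lemma \ref{spacing} gives
\begin{equation}\label{avg}
\|\bar P\psi_n-p_n\psi_n\|\le2\hbar/(t_0\Delta)=2\hbar\Delta .
\end{equation}
Moreover, $\|(1-\Theta)P\psi_n\|\le\|[H,P]\psi_n\|=O(\hbar)$. Hence
\[
\sqrt{p_n(1-p_n)}=\|P\psi_n-p_n\psi_n\|\le3\mu .
\]
So either $\|(1-P)\psi_n\|\le5\mu$ or $\|P\psi_n\|\le5\mu$. We call these the
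upper and lower types. For small $\mu$, continuity shows that the type does not
change with $b$ while $\lambda_n\in[1,3]$.

The two types move in opposite directions. Let $\la\cdot\ra$ denote expectation
in $\psi_n$. The virial theorem gives
\[
\lambda_n=\la X^2\ra+\tfrac32b\,\la X\sigma_3\ra+\tfrac12g\,\la\sigma_1\ra .
\]
Since $\|X^2\psi_n\|\le C$, we have $\la X^2\ra\le C\la|X|\ra^{1/2}$. Then
$\lambda_n\ge1$ forces $\la|X|\ra\ge c$. Also
$\partial_b\lambda_n=\la X\sigma_3\ra$ and $\|X\sigma_3-|X|(2P-1)\|\le g$. If
$\mu$ and $g_0$ are small, it follows that $\partial_b\lambda_n\ge c_3$ for the
upper type and $\partial_b\lambda_n\le-c_3$ for the lower type. Here $c_3>0$ is
an absolute constant.

Let $s=\min(c_3/2,1/4)$ and $b=1$. Take a Gaussian wave packet at $X=1$ in the
upper level with classical energy $6-s$, and one in the lower level with energy
$6+s$. Symmetrize and normalize them to get $\phi_+$ and $\phi_-$. Then
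$P\phi_+=\phi_+$, $P\phi_-=0$, and $(H-6\pm s)\phi_\pm=o(1)$. Up to $o(1)$,
$\phi_\pm$ is a combination of the $\psi_n$ with $|\lambda_n-2\pm s|\le s/2$,
and there are at most $1+1/\Delta$ of these. By (\ref{avg}), a weighted mean of
the corresponding $p_n$ lies within $2\mu+o(1)$ of
$\la\phi_\pm,P\phi_\pm\ra$.

So there are an eigenvalue of upper type in $[2-3s/2,\,2-s/2]$ and one of lower
type in $[2+s/2,\,2+3s/2]$. As $b$ increases they approach each other at a rate
of at least $2c_3$, and they meet at some $b\le1+3s/(2c_3)<2$. This contradicts
the simplicity of the eigenvalues.
\end{proof}

\section{Technicalities}\label{tech}

We now supply the three proofs that were postponed.

\begin{proof}[Proof of Lemma \ref{twist}]
Suppose that the nuclei $X_j^0\in\R^3$ are at mutual distances at least $\ell$.
Choose $\tau\in C_c^\infty(\R^3)$ with $\tau(0)=1$ and support in $|x|<\ell$.
Set
\[
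\Upsilon_X(x)=x+\sum_j(X_j-X_j^0)\,\tau(x-X_j^0).
\]
Then $\Upsilon_X(X_j^0)=X_j$. For complex $X$ with $|X-X^0|<r_0$ and $r_0$
small, $\|d\Upsilon_X-1\|\le1/10$. For real $X$, define
\[
(U(X)v)(x_1,x_2,\dots)=\prod_n\det d\Upsilon_X(x_n)^{1/2}\;
v(\Upsilon_X(x_1),\Upsilon_X(x_2),\dots).
\]
This operator is unitary, commutes with permutations, and is bounded with
bounded inverse on the Sobolev spaces $\cH^1$ and $\cH^2$.

Each $\cA_j=-(\partial_jU)U^{-1}$ is a first order operator
$-\sum_n\big(Y(x_n)\cdot\nabla_n+\frac12\,{\rm div}\,Y(x_n)\big)$, where
$Y=(d\Upsilon_X)^{-1}\partial_j\Upsilon_X$. The conjugated Laplacian has second
order. The coefficients of these operators are holomorphic in $X$, and they are
bounded together with their $x$ derivatives.

For $x\ne x'$, write $\Upsilon_X(x)-\Upsilon_X(x')=|x-x'|(e+z)$. Here $e$ is a
real unit vector, and $z$ is affine in $X$ with $|z|\le1/10$. Thus
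\[
|\Upsilon_X(x)-\Upsilon_X(x')|^{-1}
=|x-x'|^{-1}\big((e+z)\cdot(e+z)\big)^{-1/2},
\]
and the last factor is bounded and holomorphic in $X$. Taking $x$ and $x'$ among
the $x_n$ and the $X_j^0$ covers all the potentials in (\ref{coulomb}). Hardy's
inequality now gives the upper bounds in {\bf H$_0$}. It also gives
$\|v\|_2\le C(\|h(X)v\|+\|v\|)\le2C\|h(X)v\|$, and this bound transfers to
$\tilde h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{regular}]
We work in the direct sum of the charts and write $\psi$ for $\vec\psi$. Let
$\mathsf D=(\Lambda,\hbar\partial_1,\dots,\hbar\partial_d)$. The form of $H$ is
$\int\la\mathsf Du,\mathsf a\,\mathsf Dv\ra$, where $\mathsf a(y)$ is a matrix
of operators. By {\bf H$_0$} and interpolation, $\mathsf a$ is bounded and
holomorphic near $B_{3R}$. It satisfies $\mathsf a\ge c$ for real $y$, because
$\Lambda^2\le M\tilde h$. Since $H$ preserves $\cK$, difference quotients show
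that every $\mathsf D\partial^\alpha\psi$ is locally square integrable.

Choose $\zeta\in C_c^\infty(B_{3R})$ with $0\le\zeta\le1$ and $\zeta=1$ on
$B_{2R}$. Let $m_j$ be the supremum of
$\|\zeta^{j+1}\mathsf D(\hbar\partial)^\alpha\psi\|$ over $|\alpha|=j$ and unit
vectors in $\cK$. Then $m_0\le C$.

Let $1\le j\le1/\hbar$, $|\alpha|=j$, $u=(\hbar\partial)^\alpha\psi$, and
$x=\|\zeta^{j+1}\mathsf Du\|$. We have $\|\zeta^ju\|\le m_{j-1}$ and
$\|\zeta^j(\hbar\partial)^\alpha H\psi\|\le\cE_2m_{j-1}$. Apply
$(\hbar\partial)^\alpha$ to the equation
$\mathsf D^*\mathsf a\mathsf D\psi=H\psi$, and test it against
$\zeta^{2j+2}u$. Since $\hbar j\le1$,
\[
\mathsf D(\zeta^{2j+2}u)=\zeta^{j+1}\big(\zeta^{j+1}\mathsf Du+u'\big)
\quad\mbox{with}\quad\|u'\|\le Cm_{j-1}.
\]
Cauchy's formula gives
$\binom\alpha\beta\|(\hbar\partial)^\beta\mathsf a\|
\le C(C\hbar j)^{|\beta|}\le C^{|\beta|+1}$. Therefore
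\[
c\,x^2\le(x+m_{j-1})\sum_{l=1}^jC^l\,m_{j-l}.
\]
This yields $m_j\le\sum_{l=1}^jC_1^l\,m_{j-l}$, and by induction
$m_j\le m_0(2C_1)^j$. We have proved the lemma with $\cH^1$ in place of $\cH^2$.

To finish, write the equation as
\[
\Big(\tilde h-\frac{\hbar^2}2\sum_j\cA_j^2\Big)\psi
=H\psi+\frac{\hbar^2}2\sum_j
\big(\partial_j^2+2\cA_j\partial_j+(\partial_j\cA_j)\big)\psi .
\]
The right side obeys the required bounds in $\cH^0$. For small $\hbar$, the
operator on the left has a bounded holomorphic inverse on a fixed complex
neighborhood of $B_{2R}$, both from $\cH^{-1}$ to $\cH^1$ and from $\cH^0$ to
$\cH^2$. Leibniz' rule completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{spacing}]
Let $u$ and $v$ be real orthonormal eigenvectors with eigenvalues
$\lambda\in[1,3]$ and $\lambda'$. Suppose that $|\lambda-\lambda'|<\Delta$. Put
\[
\mathcal I=\{s:\ (s-\lambda)^2\le2b^2s+g^2/4\},
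\]
and let $\mathcal I'$ be the $g^2$-neighborhood of this interval. For small $g$,
$\mathcal I'\subset[c,C]$.

First, every unit vector $w$ in the span of $u$ and $v$ is concentrated on the
sites with $s_n\in\mathcal I'$. To see this, let $\xi$ be smooth, equal to $1$
off $\mathcal I'$ and to $0$ within $g^2/2$ of $\mathcal I$. Then
$w'=\xi(H_{\rm osc})w$ satisfies $(H-4-\lambda)w'=o(1)$. Since
$(bX\sigma_3+g\sigma_1/2)^2\le2b^2H_{\rm osc}+g^2/4$, we get
\[
\big\la w',\big((H_{\rm osc}-\lambda)^2-2b^2H_{\rm osc}-g^2/4\big)w'\big\ra
\le o(1).
\]
The polynomial here is at least $cg^2$ on $\supp\xi$. So $w'=o(1)$.

Next we bound the transfer matrices on $\mathcal I'$. Up to $O(\hbar)$, two
successive steps of the eigenvalue recursion are given by a matrix
$\mathsf M(s_n)$ with
\[
\det\mathsf M(s)=1,\qquad
{\rm tr}\,\mathsf M(s)=\frac{2\big((s-\lambda)^2-g^2/4\big)}{b^2s}-2 .
\]
The spectral radius $\varrho(s)$ of $\mathsf M(s)$ is $1$ on $\mathcal I$, except
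where $|s-\lambda|<g/2$. There it is at most $e^{Cg}$. On
$\mathcal I'\setminus\mathcal I$, a set of length $2g^2$, it is at most $C$. By
triangularization, $\|\mathsf M(s)^\ell\|\le C\ell\,\varrho(s)^\ell$.

Fix $\ell$ with $\log(2C\ell)\le g^2\ell$, and group the double steps into blocks
of $\ell$. For small $\hbar$, a block that starts at $s$ has norm at most
$2C\ell\,\varrho(s)^\ell$. So every transfer matrix between sites in
$\mathcal I'$ has norm at most $e^{Cg^2/\hbar}$. The same holds for its inverse,
because its determinant is a ratio of two of the $a_n$.

Finally, fix a site $n$ in $\mathcal I$. We have
\[
a_n\,|u_nv_{n+1}-u_{n+1}v_n|
=|\lambda-\lambda'|\,\Big|\sum_{k\le n}u_kv_k\Big|\le\Delta .
\]
Hence some unit vector $w$ in the span has $|w_n|+|w_{n+1}|\le C\sqrt\Delta$. It
solves the recursion for $\lambda$ up to errors of size $\Delta$. By variation of
constants, $|w_k|\le C\hbar^{-1}e^{Cg^2/\hbar}\sqrt\Delta$ whenever
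$s_k\in\mathcal I'$. If $c_2$ is large, this contradicts the concentration of $w$
on these $O(1/\hbar)$ sites.
\end{proof}

\end{document}
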